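\documentclass[12pt]{amsart}

\usepackage{amsfonts, amsmath, amsthm, amssymb}
\usepackage[parfill]{parskip}
\usepackage[colorlinks,citecolor=cyan,linkcolor=magenta]{hyperref}
\usepackage[nameinlink]{cleveref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rmk}[thm]{Remark}
\numberwithin{equation}{section}

\renewcommand{\epsilon}{\varepsilon}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\Rect}{\operatorname{Rect}}

\begin{document}

\title[Minimum dilatations with many punctures]{The minimum dilatation problem on surfaces with many punctures}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the smallest dilatation $\delta_{g,n}$ of a pseudo-Anosov map on the surface of genus $g$ with $n$ punctures, for every $g\ge2$ and all sufficiently large $n$. It is the largest real root of an explicit polynomial, which depends on the common factors of $n$ and $g-1$. In particular $n\log\delta_{g,n}/\log n$ tends to $1$ as $n\to\infty$, which answers a question of Kin and Takasawa. The proof reconstructs a minimizer from the edges of its veering triangulation that start at a short periodic orbit.
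\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

Farb, Leininger, and Margalit (\cite{FLM11}) showed that pseudo-Anosov maps of bounded normalized dilatation come from finitely many 3-manifolds. Agol (\cite{Ago11}) and Agol and Tsang (\cite{AT24}) made this quantitative using veering triangulations. One goal of these estimates, discussed at the end of \cite{AT24}, is the \textit{minimum dilatation problem}: find the smallest dilatation $\delta_{g,n}$ of an orientation-preserving pseudo-Anosov map on the surface $S_{g,n}$ of genus $g$ with $n$ punctures.

Tsang (\cite{Tsa23}) has since used veering triangulations to find the smallest normalized dilatations of fully punctured maps. The numbers $\delta_{g,n}$ themselves have been computed for a few small surfaces (see \cite{SKL02}, \cite{HS07}, \cite{CH08}, \cite{LT11}), and by Tsang and Zeng (\cite{TZ24}) for $g=0$ and all large $n$. To our knowledge no value with $g\ge3$ was known. For fixed $g\ge2$, Tsai (\cite{Tsai09}) proved that $\log\delta_{g,n}$ has order $(\log n)/n$, and Yazdi (\cite{Yaz18}) improved the lower bound. Kin and Takasawa (\cite{KT16}) showed that $\limsup_n n\log\delta_{g,n}/\log n\le2$ for infinitely many $g$. They asked whether the limit exists, and for its value.

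In this paper we solve the problem in every genus $g\ge2$, for all but finitely many $n$.

\begin{thm}\label{thm:main}
For each $g\ge2$ there is $n_0(g)$ such that the following holds for $n\ge n_0(g)$. Let $\ell$ be the largest divisor of $g-1$ that is coprime to $n$, and let $R=2g-2+\ell$. Then $\log\delta_{g,n}$ is the unique positive solution $s$ of
\begin{equation}\label{eq:main}
\cosh((n+R)s)=\cosh(ns)+\cosh(Rs)+2\sum_{i=1}^{(g-1)/\ell}\cosh(i\ell s).
\end{equation}
The singularities of any minimizer are $n$ points with one prong, an orbit of $n+R$ points with three prongs, and an orbit of $\ell$ points with $R/\ell$ prongs.
\end{thm}

For example, when $n$ is large, $\delta_{2,n}$ is the largest real root of
$$x^{2n+6}-x^{2n+3}-x^{n+6}-2x^{n+4}-2x^{n+2}-x^n-x^3+1.$$

\begin{cor}\label{cor:asymp}
For fixed $g\ge2$ and $n\to\infty$,
$$n\log\delta_{g,n}=\log n-\log\log n+\log\frac2\ell+o(1).$$
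In particular $n\log\delta_{g,n}/\log n\to1$.
\end{cor}

The normalized dilatations of the minimizers thus tend to infinity, so the finiteness theorems above do not reduce the problem to a finite search. We work instead with individual edges of the veering triangulation, in Gu\'eritaud's description by rectangles (\cite{Gue16}). Following Tsai, we start from a periodic orbit of bounded period, which the Lefschetz formula provides. When the dilatation is small, about $n$ iterates of an edge at this orbit are disjoint. A surface of bounded genus has room for these in essentially one way. This determines the flat structure of the map up to finitely many integer parameters, over which we then minimize.

The paper is arranged as follows. \Cref{sec:background} collects some standard facts. In \Cref{sec:models} we describe a family of flat surfaces, compute their dilatations, and prove the upper bound. In \Cref{sec:short,sec:twist} we study the edges at a short orbit of an arbitrary map of small dilatation. In \Cref{sec:lower} we deduce that the map belongs to our family, and prove the lower bound. \Cref{sec:questions} lists some questions.

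{\bf Notational conventions.}
\begin{itemize}
\item The genus $g\ge2$ is fixed and $n$ is large. The symbols $O(\cdot)$, $o(\cdot)$ and $\asymp$ refer to $n\to\infty$, with bounds depending only on $g$.
\item For a dilatation $\lambda$, we write $s=\log\lambda$ and $t=\lambda^{-1}$.
\end{itemize}

\section{Background: flat structures and rectangles}\label{sec:background}

We fill in the punctures, and regard a pseudo-Anosov map $f$ of $S_{g,n}$ as a map of the closed surface $S$ that permutes $n$ marked points. The invariant foliations give $S$ a flat metric with cone points. It has positively oriented coordinates $(u,v)$, defined up to translations and half-turns, in which $f$ has linear part $\pm\mathrm{diag}(\lambda,t)$. See \cite{FLP79}.

A point of cone angle $p\pi$ is \textit{$p$-pronged}. It is the endpoint of $p$ horizontal and $p$ vertical half-leaves, called \textit{prongs}, which bound $2p$ \textit{quadrants}. A quadrant is \textit{positive} or \textit{negative} according to the sign of the slopes in it. No horizontal or vertical segment has both ends at periodic points. Only marked points can be 1-pronged, so the Gauss--Bonnet formula gives
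\begin{equation}\label{eq:budget}
\sum_{z\,:\,p(z)\ge2}(p(z)-2)\le n+4g-4.
\end{equation}

\begin{defn}
Let $Z$ be a finite $f$-invariant set containing the cone points. An \textit{edge} is a diagonal $e$ of an immersed rectangle $\Rect(e)$, with horizontal and vertical sides, that meets $Z$ exactly at the two ends of $e$. Edges are \textit{disjoint} if their interiors are, and otherwise they \textit{cross}.
\end{defn}

By \cite{Gue16}, the $f$-orbits of edges are the edges of the veering triangulation of the mapping torus of $f|_{S\setminus Z}$. We need one familiar property; compare \cite{MT17}.

\begin{lemma}\label{lemma:cross}
Suppose two distinct edges cross, and develop their rectangles into the plane from a crossing point. Then one rectangle passes through the other from left to right, avoiding its top and bottom.
\end{lemma}
\begin{proof}
Each side of each rectangle contains a point of $Z$. If two sides were collinear, these points would coincide, and the diagonals could not cross. No side of one rectangle lies in the interior of the other. The only configuration left, besides the stated one, is that each rectangle contains exactly one corner of the other. These corners are not in $Z$. But then both ends of one diagonal lie on the same side of the other.
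\end{proof}

\begin{lemma}\label{lemma:genus}
Let $c_1,\dots,c_k$ be arcs in $S$ from $x$ to $x'$, embedded and disjoint except at their ends. Suppose that they occur in this order clockwise at both ends, or counterclockwise at both ends. If $x=x'$, suppose that the two families of ends lie in disjoint angular intervals. Then $k\le2g+2$.
\end{lemma}
\begin{proof}
If $x=x'$, pull the two families of ends apart. A neighborhood of the resulting graph has Euler characteristic $2-k$ and $\gcd(k,2)$ boundary circles. Hence $2-2g\le4-k$.
\end{proof}

The next lemma is a variant of the argument in \cite{Tsai09}.

\begin{lemma}\label{lemma:lefschetz}
For some $r_0=O(1)$, the Lefschetz number of $f^{r_0}$ on $S$ is at most $2-2g$.
\end{lemma}
\begin{proof}
Let $\alpha_1,\dots,\alpha_{2g}$ be the eigenvalues of $f$ on $H_1(S)$. Dirichlet's approximation theorem gives $1\le r_0=O(1)$ with $\cos(r_0\arg\alpha_i)>1-\frac1{2g}$ for all $i$. Since $\prod|\alpha_i|=1$, we have $\sum|\alpha_i|^{r_0}\ge2g$. So the integer $\sum\alpha_i^{r_0}$ exceeds $2g-1$.
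\end{proof}

Recall that a $p$-pronged fixed point has index $1-p$ if its prongs are fixed, and index $1$ otherwise.

\section{Crosses and their closings}\label{sec:models}

\subsection{Crosses}

Fix an integer $r\ge1$, residues $\mu,\nu\in\Z/r$ with $\gcd(r,\mu)=\gcd(r,\nu)=h$, and real numbers $\lambda>1$ and $a,a',b,b'>0$. Put $\rho=\lambda^r-1$.

For $k\in\Z/r$, let $\cA_k$ be the closed region of the quadrant $u,v\ge0$ between the axes and the polygonal line through the points $(a\lambda^i,a't^i)$, $i\equiv k$. Define $\cB_k$ likewise in the quadrant $u\ge0\ge v$, using the points $(b\lambda^i,-b't^i)$. On both lines, call the $i$-th vertex $w_i$. The segments from $w_i$ to $w_{i+r}$, and also their vectors, are denoted by
$$\sigma^A_i=\rho\,(a\lambda^i,-a't^{i+r}),\qquad \sigma^B_i=\rho\,(b\lambda^i,b't^{i+r}).$$
Let $P_i$ be the parallelogram spanned by $\sigma_i^A$ and $\sigma_i^B$, divided by the half-turn about its center. It is a bigon with corners $w_i,w_{i+r}$ and one cone point $y_i$ of angle $\pi$.

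\begin{defn}
The \textit{cross} $E$ with these parameters is the following flat surface. Glue $\cB_k$ to $\cA_{k+\mu}$ along the horizontal axis, and to $\cA_{k+\nu}$ along the vertical axis. Glue each $P_i$ in along $\sigma_i^A$ and $\sigma_i^B$. The map $\mathrm{diag}(\lambda,t)$ induces a homeomorphism $f$ of $E$ that raises all indices by one.
\end{defn}

Six horizontal or vertical directions meet at $w_i$, so $w_i$ is 3-pronged. The origins are identified to
$$j=\gcd(r,\mu-\nu)$$
points, the \textit{centers}, each with $r/j$ prongs. The surface $E$ has $h$ components, and the component of $w_i$ is determined by $i$ modulo $h$.

Let $H$ be $E$ with the centers and their vertical prongs removed. It consists of the bigons and the \textit{arms} $(\cB_k\cup\cA_{k+\mu})\cap\{u>0\}$. Slit each $P_{i-r}$ from $y_{i-r}$ to $w_i$. It opens into a triangle with apex $w_{i-r}$ whose base is the doubled slit, and $H$ becomes a translation surface. Oriented from the end of $\sigma^A_{i-r}$ to the end of $\sigma^B_{i-r}$, the base has vector
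$$c^H_i=\rho\,\big((b-a)\lambda^{i-r},\,(a'+b')t^i\big).$$

Similarly, let $V$ be $E$ with the centers and their horizontal prongs removed. Its arms are $((-\cB_k)\cup\cA_{k+\nu})\cap\{v>0\}$. This time slit $P_i$ from $y_i$ to $w_i$, getting a triangle with apex $w_{i+r}$. Oriented from the $B$ side to the $A$ side, its base has vector
$$c^V_i=\rho\,\big(-(a+b)\lambda^i,\,(a'-b')t^{i+r}\big).$$
In both cases the triangle lies to the left of its base. Before slitting, each of $H$ and $V$ is a union of $h$ open annuli.

\begin{defn}
A cross together with an integer $q$, both depending on $n$, is \textit{balanced} if
$$r=O(1),\quad s=o(1),\quad s\lambda^q\asymp1,\quad a/b=1+O(s),\quad a'/b'=1+O(s).$$
We then rescale the two coordinates so that $a+b=2$ and $a'+b'=2/s$.
\end{defn}

Give $w_i$ the \textit{level} $i$, and interpolate linearly along the sides of the arms. At levels $O(1)$, the surface $V$ of a balanced cross looks as follows, up to errors $o(1)$. The arms are vertical strips of width $2$, and the triangles between them have width $0$. The level decreases at unit speed as one goes up. It is unchanged across a triangle, and it rises by
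$$\tau=\log_\lambda(a'/b')=O(1)$$
when one crosses an arm from left to right. In particular a path of bounded length changes the level by a bounded amount. At levels $q+O(1)$, the surface $H$ looks the same, turned on its side. There the vertices are spaced $\rho\lambda^q\asymp1$ apart, and the arms have height $2t^q/s\asymp1$.

\subsection{Closings}

\begin{defn}
A \textit{closing} of a balanced cross is an isometry $\Psi:H\to V$ that preserves the orientation and the horizontal direction, commutes with $f$, and sends $w_{i+q}$ to $w_i$.
\end{defn}

At the levels just described, a slit is the only saddle connection of length $o(1)$ at its 1-pronged end. So $\Psi$ takes the slit at $w_{i+q}$ to the slit at $w_i$, and $\Psi(y_{i+q-r})=y_i$.

Choose core curves $\Gamma$ for the annuli of $V$ at bounded level, avoiding the cone points. Then $\Gamma$ and $\Psi^{-1}\Gamma$ are disjoint in $E$ and bound a compact subsurface. Gluing them by $\Psi$ gives a closed flat surface $E/\Psi$. Moving $\Gamma$ by a bounded amount does not change the result, so $f$ descends to $E/\Psi$. This surface contains $q$ points $w_i$, $q-r$ points $y_i$, and the $j$ centers. It is connected exactly when $\gcd(q,h)=1$.

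\begin{prop}\label{prop:equation}
Suppose a balanced cross has a closing, and put $m=q-r$. After possibly reversing the orientation, there is a positive multiple $\kappa=O(1)$ of $r/h$ with the following properties.
\begin{enumerate}
\item For $0<i<\kappa$ there is an integer $e_i\equiv i\nu\pmod r$ with $ir/\kappa<e_i<ir/\kappa+r$, and
\begin{equation}\label{eq:closing}
\cosh((m+r)s)=\cosh(ms)+\cosh(rs)+\sum_{i=1}^{\kappa-1}\cosh((e_i-r)s).
\end{equation}
\item If $\kappa=r/h$, then $j=h$.
\end{enumerate}
\end{prop}
\begin{proof}
Between the slit surfaces, $\Psi$ has derivative $\pm1$, with the same sign on all components. Reversing the orientation exchanges $A$ and $B$, negates $\mu$ and $\nu$, and changes this sign. So we can assume that the sign is $+$. Then $c^H_{i+q}=c^V_i$, which says that
\begin{equation}\label{eq:ab}
a=sa'=1+t^m,\qquad b=sb'=1-t^m.
\end{equation}
In particular $\tau=2t^m/s+o(1)$, which up to $o(1)$ is the height of the arms of $H$. Also $c_i^V$ points up and to the left, with slope $\asymp1$ in absolute value.

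The segment $\Psi(\sigma^B_q)$ runs from $w_0$ to $w_r$, towards the right, with slope $o(1)$. The only such direction at $w_0$ leads into the arm that has $w_0$ on its left side. The segment is the upper side of a triangle lying to the left of $c_r^V$, so it arrives at the head of $c^V_r$, through the arm that has $w_r$ on its right side. Let $\kappa$ be the number of arms that it crosses. Then $\kappa=O(1)$ and $\kappa\tau=r+o(1)$.

The vertices on the right side of the $i$-th arm have indices congruent to $i\nu$. Taking $i=\kappa$ shows that $r/h$ divides $\kappa$. For $0<i<\kappa$, the segment leaves the $i$-th arm at level $ir/\kappa+o(1)$. This point is not within $o(1)$ of a vertex, as one sees in $H$. So $e_i$ exists, and $w_{e_i}$ is the apex of the triangle crossed next. The defining conditions give $e_i+e_{\kappa-i}=2r$.

Adding the vectors from $w_0$ to $w_{e_1}$, from $w_{e_1}$ to $w_{e_2}$, and so on, we get
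\begin{equation}\label{eq:vector}
\sigma^B_q=\Big(b+a\lambda^r+(a+b)\sum_i\lambda^{e_i},\ \ a't^r-b'+(a'-b')\sum_it^{e_i}\Big).
\end{equation}
Substitute \eqref{eq:ab}. The first coordinate becomes
$$\lambda^{m+r}+t^{m+r}-\lambda^m-t^m-\lambda^r-t^r=2\sum_i\lambda^{e_i-r},$$
and the second becomes the same equation with $t^{e_i-r}$ on the right. Since $e_i+e_{\kappa-i}=2r$, each is equivalent to \eqref{eq:closing}. This proves (1).

For (2), put $d=r/h$, $\mu=h\mu'$ and $\nu=h\nu'$, so that $\mu'$ and $\nu'$ are units modulo $d$. If $\kappa=d$, then $\tau=h+o(1)$. Consider the image of the arm of $H$ lying above $\sigma_q^B$. Its upper side contains a vertex with index congruent to $\mu$. This vertex is at height $h+o(1)$ above the point of level $ih+o(1)$ where the lower side leaves the $i$-th arm of $V$, for some $i$. Hence $\mu'\equiv i-1\equiv i\nu'\pmod d$. It follows that $\mu'-\nu'\equiv(i-1)\nu'\equiv\mu'\nu'$ is a unit, so $j=h$.
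\end{proof}

\begin{rmk}
Setting $\kappa=r=m=1$ in \eqref{eq:closing} gives $\lambda^4-2\lambda^3-2\lambda+1=0$, the equation for the smallest dilatation of a 4-braid (\cite{SKL02}).
\end{rmk}

\subsection{The upper bound}

Divide \eqref{eq:main} by $\cosh((n+R)s)$. The right side then decreases strictly from $R/\ell+1$ to $0$ as $s$ goes from $0$ to $\infty$. So there is a unique positive solution $s_0=\log\lambda_0$, and the left side of \eqref{eq:main} is at least the right side exactly when $s\ge s_0$. The identity
\begin{equation}\label{eq:sinh}
\cosh((n+R)s)-\cosh(ns)=2\sinh((n+R/2)s)\sinh(Rs/2)
\end{equation}
shows that $s_0\to0$ and $ns_0\to\infty$, and then that
\begin{equation}\label{eq:size}
s_0\lambda_0^n=2/\ell+o(1).
\end{equation}

\begin{prop}\label{prop:upper}
For large $n$, there is a pseudo-Anosov map on $S_{g,n}$ with dilatation $\lambda_0$.
\end{prop}
\begin{proof}
Take the cross with
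$$r=R,\quad\mu=g-1,\quad\nu=-\ell,\quad\lambda=\lambda_0,\quad q=n+R,$$
and with $a,a',b,b'$ given by \eqref{eq:ab} for $m=n$. The number $d=R/\ell$ is odd and $\mu=\ell(d-1)/2$, so $h=j=\ell$. By \eqref{eq:size} the cross is balanced and $\tau=\ell+o(1)$. We construct a closing.

Go horizontally to the right from $w_0$ in $V$. We leave the $i$-th arm at level $i\ell+o(1)$, along a side whose vertices have levels congruent to $-i\ell$. As $d$ is odd, we stay away from the vertices for $0<i<d$, and for $i=d$ we arrive within $o(1)$ of $w_r$. So there is a thin Euclidean triangle $T$ in the slit surface with apex $w_0$ and base $c^V_r$.

The upper side of $T$ is given by the right side of \eqref{eq:vector} with $\kappa=d$. Here $e_i-r=-i\ell$ for $i<d/2$, and $e_i-r=(d-i)\ell$ for $i>d/2$. So \eqref{eq:closing} is the same as \eqref{eq:main}, and both coordinates of \eqref{eq:vector} hold. Since also $c^V_r=c^H_{q+r}$, the triangle $T$ is a translate of the triangle of $H$ with apex $w_q$.

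The triangles $f^kT$, with $k$ in a fixed class modulo $r$, form a chain. At bounded levels the $r$ chains are within $o(1)$ of disjoint horizontal lines. By equivariance they cut $V$ into $f^r$-invariant strips with no interior cone points. The vertices on the right side of the $i$-th arm lie at heights congruent to $2i\ell$ above the chain of $T$. The least positive such height is $\ell$. It occurs for $i=(d+1)/2$, at the vertex $w_{g-1}$. So the strip above the chain with indices $k$ is bounded by the chain with indices $k+\mu$.

Develop a strip into the plane, with the origin at the fixed point of the affine map $f^r$. Each side is a polygonal line whose vertices form an $f^r$-orbit, so it is determined by the vectors of its segments. These are the vectors $\sigma^B_{q+k}$ below and $\sigma^A_{q+k+\mu}$ above. Hence the strip is isometric to an arm of $H$. These isometries and those of the triangles fit together into a closing $\Psi$.

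The surface $E/\Psi$ is connected because $\gcd(n,\ell)=1$. The sum of $p-2$ over its cone points is $-n+(n+R)+(R-2\ell)=4g-4$, so it has genus $g$. Puncture it at the $n$ points $y_i$.
\end{proof}

\section{Edges at a short orbit}\label{sec:short}

From now on, $f$ is any pseudo-Anosov map on $S_{g,n}$ with dilatation $\lambda\le\lambda_0$. By \eqref{eq:size},
\begin{equation}\label{eq:small}
s=o(1),\qquad s\lambda^n\le3.
\end{equation}
Let $X$ be the set of fixed points of $f^{r_0}$ of negative index. By \Cref{lemma:lefschetz} it is nonempty. Its points have at least two prongs. Let $r=O(1)$ be the least positive integer such that $F=f^r$ fixes every prong at $X$, and put $\rho=\lambda^r-1\asymp s$. Let $Z$ be the union of $X$ and the cone points.

\subsection{Sectors}

Consider a quadrant at a point $x\in X$, with coordinates $u,v\ge0$. Let $\epsilon$ be the largest number such that these coordinates extend to an immersion of the \textit{sector} $\{uv<\epsilon\}$ that meets $Z$ only at the origin. The $F$-images of a small square show that $\epsilon>0$, and $\epsilon<\infty$ because every point is within bounded distance of $Z$. The hyperbola $uv=\epsilon$ is compact modulo $F$, so it contains a point $z$ of $Z$. The segment $e$ from $x$ to $z$ is an edge, and $\Rect(e)$ has area $\epsilon$.

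We choose one such edge for each $f$-orbit of quadrants, and write $e_k=f^ke$. \textit{In what follows, all edges are of this form}, and are oriented away from $X$. The edges $e_0,e_r,e_{2r},\dots$ lie in one quadrant. They are in clockwise order if it is positive, and in counterclockwise order if it is negative.

If a point lies at distance $u>0$ along a horizontal prong of $X$ and at distance $v>0$ along a vertical prong of $X$, we call $uv$ its \textit{action}.

\begin{lemma}\label{lemma:action}
If either of these two prongs bounds a sector $\{uv<\epsilon\}$, then the action is at least $\epsilon/\rho$.
\end{lemma}
\begin{proof}
Replacing $f$ by $f^{-1}$ if necessary, suppose the vertical prong bounds the sector. Let $\zeta$ be a point on it with action $uv<\epsilon/\rho$. The horizontal leaf through $\zeta$ runs in the sector for a length $\epsilon/v>\rho u$. Both $F\zeta$ and $F^{-1}\zeta$ lie on this leaf within $\rho u$ of $\zeta$, on opposite sides. So one of them is a point $(u',v)$ of the sector with $u'\le\rho u$.

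This point lies on our vertical prong, at distance at most $\lambda^rv$ along it. Following the prong from there to $(u',0)$, we find a point on it with action at most $\rho u(\lambda^r+1)v\le uv/2$. Repeating this gives arbitrarily small actions. But the action is $f$-invariant, so we can arrange that $u$ and $v$ are both small, and short initial segments of prongs meet only in $X$.
\end{proof}

\begin{lemma}\label{lemma:edges}
Let $e$ be an edge.
\begin{enumerate}
\item Its terminal point $z$ is not in $X$, and has at least three prongs.
\item The interior of $\Rect(e)$ is embedded.
\item If $e$ crosses another edge, their absolute slopes differ by a factor of at least $\rho^{-2}$.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) If $z\in X$, a corner of $\Rect(e)$ has action $\epsilon$, contrary to \Cref{lemma:action}. So $z$ is a cone point. Suppose that it is 1-pronged. Let $\zeta$ move along the hyperbola from $z$ to the next point $z'$ of $Z$, which comes no later than $Fz$. As $\lambda^r<2$, the reflected point $2z-\zeta$ stays in the open sector. The two paths have the same image in $S$ near $z$, since the cone angle is $\pi$, and hence throughout. So $2z-z'$ maps to $Z$, a contradiction.

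(2) Otherwise, develop two copies of $\Rect(e)$ from a point of overlap. They do not coincide, since a half-turn would exchange $x$ and $z$. As in \Cref{lemma:cross}, no two sides are collinear. So a corner of one copy, not in $Z$, lies in the interior of the other. The prong of $x$ through this corner crosses the other copy, and gives a point of action at most $2\epsilon$. This contradicts \Cref{lemma:action}.

(3) Suppose $\Rect(e)$, of area $\epsilon$, passes from left to right through $\Rect(e')$, of area $\epsilon'$. A horizontal side of the first and a vertical side of the second lie on prongs of $X$. By \Cref{lemma:action},
$$\mathrm{width}(e)\,\mathrm{height}(e')\ge\max(\epsilon,\epsilon')/\rho\ge\sqrt{\epsilon\epsilon'}/\rho.$$
Now square and divide by $\epsilon\epsilon'$.
\end{proof}

Put $N=\lfloor\log_\lambda(1/\rho)\rfloor$. Since $f$ divides slopes by $\lambda^2$, any $N$ consecutive iterates of an edge are disjoint. They are saddle connections for a set of $O(n)$ points containing the cone points, so $N=O(n)$. Together with \eqref{eq:small}, this gives
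\begin{equation}\label{eq:N}
1/s=o(n),\qquad N\ge n-O(1/s).
\end{equation}

\subsection{The two orbits of quadrants}

\begin{prop}\label{prop:two}
There are exactly two $f$-orbits of quadrants at $X$, one positive and one negative. Their edges end on the same periodic orbit. This orbit is 3-pronged, and its period $q$ satisfies $N-O(1)\le q\le n+O(1)$. The rectangles of the two edges have comparable areas.
\end{prop}
\begin{proof}
Call an edge $e$ \textit{long} if the period $q$ of its terminal point exceeds $(2g+3)r$. In that case consider the $2g+3$ arcs $e_{ir}\cup e_{ir+q}$, $0\le i\le2g+2$. They occur in the same order at both ends. By \Cref{lemma:genus}, two of the edges involved cross. Hence
\begin{equation}\label{eq:return}
e_k\text{ crosses }e_0\text{ for some }0<k\le q+O(1),
\end{equation}
and so $q\ge N-O(1)$. By \Cref{lemma:edges}(1), the terminal orbit of a long edge contributes at least $N-O(1)$ to \eqref{eq:budget}.

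Now take edges from two different orbits of quadrants, and suppose that $k\ge1$ of the two are not long. By \Cref{lemma:edges}(3) we can choose $N$ iterates of each of these, all disjoint. They form a graph with $O(1)$ vertices and $kN$ edges, which has at least $kN-O(1)$ complementary discs. By Gauss--Bonnet, the angle sum of each disc is a positive multiple of $\pi$. So the vertices contribute at least $kN-O(1)$ to \eqref{eq:budget}. They have bounded period, so none is the terminal point of a long edge.

By \eqref{eq:N}, the sum \eqref{eq:budget} cannot be as large as $2N-O(1)$. So both edges are long, they end on the same orbit, and this orbit is 3-pronged. Index their iterates $e_k,e'_k$ so that $e_k$ and $e'_k$ have the same terminal point. After shifting one index by a multiple of $q$, their absolute slopes differ by a factor of at most $\lambda^q$. Since $q+2n/3<2N$, all the edges $e_k,e'_k$ with $|k|\le n/6$ are then disjoint. \Cref{lemma:genus}, applied to the arcs $e_{ir}\cup e'_{ir}$, shows that the two quadrants have opposite signs. So there is just one orbit of each sign.

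Finally, if $\Rect(e)$ has area $\epsilon$, then \eqref{eq:return} gives a point of action $O(\lambda^q\epsilon)=O(\epsilon/\rho)$. Every prong bounds sectors of both signs. By \Cref{lemma:action}, the area of $\Rect(e')$ is $O(\epsilon)$. The same holds with $e$ and $e'$ exchanged.
\end{proof}

In particular $X$ is a single orbit, with $r$ quadrants of each sign, and $s\lambda^q\asymp1$. Write $A_k$ and $B_k$ for the positive and negative edges, indexed as in the proof, and $w_k$ for their common terminal point. Let their widths be $a\lambda^k$ and $b\lambda^k$, and their heights $a't^k$ and $b't^k$. The bounds on areas and slopes give
\begin{equation}\label{eq:rough}
|\log_\lambda(a/b)|,\ |\log_\lambda(a'/b')|\le n/2+o(n).
\end{equation}
Define $\mu,\nu\in\Z/r$ as follows: the quadrant of $B_k$ meets that of $A_{k+\mu}$ along a horizontal prong, and that of $A_{k+\nu}$ along a vertical prong. Then $X$ has $j=\gcd(r,\mu-\nu)$ points. They have at least two prongs, so $\mu\ne\nu$.

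\section{Twisting in the closed surface}\label{sec:twist}

\subsection{An invariant graph}

Let $\beta_k$ be the arc that goes out along $A_k$ and returns to $X$ along $B_k$. The arcs $\beta_k$ with $|k|\le n/6$ form an embedded graph with vertex set $X$.

\begin{lemma}\label{lemma:discs}
The arcs $\beta_k$ and $\beta_{k+r}$ bound a disc $D_k=f^kD_0$. Its corners at $X$ are the angles between $A_k,A_{k+r}$ and between $B_k,B_{k+r}$. Its interior contains no point of $X$ and no $w_i$. A periodic point of $D_k\setminus X$ has period at least $n/4$.
\end{lemma}
\begin{proof}
All but $O(1)$ boundary circles of a neighborhood of the graph run along some $\beta_k\cup\beta_{k+r}$, through these corners. By an Euler characteristic count, at least one of them bounds a complementary disc. Applying $f$ gives all the $D_k$.

No edge starts into the interior of a corner of $D_k$ at $X$. So an edge that crosses no side of $D_k$ misses its interior. Hence the $D_k$ with $|k|,|k+r|\le n/6$ are distinct faces of the graph, which gives the bound on periods.

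By \Cref{lemma:edges}(3), the indices $i$ for which $A_i$ crosses no side of $D_0$ include an interval of length $2N-q/2-O(1)>q$. So no $w_i$ lies in the interior of $D_0$.
\end{proof}

Let $G=\beta_0\cup\dots\cup\beta_{r-1}$, a graph with one half-edge in each quadrant at $X$. A boundary circle of a thin neighborhood of $G$ crosses either only horizontal or only vertical prongs as it turns near $X$. Call it \textit{outgoing} or \textit{incoming} accordingly. Outgoing circles follow $\beta_k,\beta_{k+\mu},\dots$ and incoming circles follow $\beta_k,\beta_{k+\nu},\dots$, with indices modulo $r$. We orient them like the arcs. The disc $D_k$ lies on the outgoing side of $\beta_k$.

\begin{prop}\label{prop:annuli}
We have $r-j=2g-2$ and $\gcd(r,\mu)=\gcd(r,\nu)=:h$, and $h$ divides $g-1$. The complement of $G$ consists of $h$ annuli. Relative to $X$ and the directions of the prongs, $F$ is isotopic to the $\omega$-th power of the product of the Dehn twists in these annuli, for some $\omega\ne0$.
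\end{prop}
\begin{proof}
The negative indices of $f^{r_0}$ add up to $j-r$, so $j-r\le2-2g$ by \Cref{lemma:lefschetz}. Hence $\chi(S\setminus G)=2-2g+r-j\ge0$.

Let $Y$ be the union of the regions of $S\setminus G$ with only outgoing boundary. Then $F(Y)$ is the corresponding union for $F(G)=\beta_r\cup\dots\cup\beta_{2r-1}$. It is obtained from $Y$ by removing the discs $D_k$ along its boundary. As $F$ preserves area, $Y$ is empty. Likewise no region has only incoming boundary. So every region has $\chi\le0$, and therefore is an annulus with one boundary circle of each kind. This gives $r-j=2g-2$, and counting circles gives $\gcd(r,\mu)=\gcd(r,\nu)$.

Write $r=hd$, $\mu=h\mu'$, $\nu=h\nu'$. Then $2g-2=h(d-\gcd(d,\mu'-\nu'))$. The second factor is even, since $\mu'$ and $\nu'$ are odd when $d$ is even. So $h$ divides $g-1$.

Push $\beta_r$ back to $\beta_0$ across $D_0$. This isotopes $f$ to a map $f'$ that permutes the arcs of $G$ cyclically, and we can arrange that $f'^r$ is the identity near $G$. The isotopy moves directions at $X$ only within their quadrants. So $f'^r$ is a product of twists in the annuli, with equal powers $\omega$ because $f'$ permutes the annuli transitively. The map $f'^h$ preserves each annulus. It rotates the two boundary circles, which are oriented in parallel, by $(\mu')^{-1}/d$ and $(\nu')^{-1}/d$ of a turn, with inverses taken modulo $d$. Hence $\pm\omega\equiv(\mu')^{-1}-(\nu')^{-1}\not\equiv0\pmod d$.
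\end{proof}

\subsection{Intersection numbers}

We now use the twisting to sharpen \eqref{eq:rough}. Write $\alpha\cdot\alpha'$ for the signed number of interior crossings of two oriented arcs, and put
$$\phi_A(k)=\sum_{i=k}^{k+r-1}A_0\cdot A_{-i},\qquad\phi_B(k)=\sum_{i=k}^{k+r-1}A_0\cdot B_{-i},$$
where $A_0\cdot A_0=0$. Note that $\phi_A(k)=0$ for $0\le k\le N-r$.

\begin{lemma}\label{lemma:phi}
The following hold.
\begin{enumerate}
\item $\phi_A(k)-\phi_B(k)=O(1)$ for $0\le k\le2n$.
\item There is $k_0=n+O(1/s)$ such that $\phi_A(k+r)-\phi_A(k)$ is a nonzero constant for $k_0\le k\le1.9n$.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) The difference vanishes at $k=0$. Increasing $k$ by one changes it by $\pm A_0\cdot\partial D_{-k-r}$. This number is at most $1$ in absolute value. By \Cref{lemma:discs} it is zero unless $w_0$ is a corner of the disc, which happens for $O(1)$ values of $k$.

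(2) Let $\gamma_k$ be the arc that goes out along $A_k$ and returns along $A_{k+q}$. Let $J=J^1\cup\dots\cup J^h$ be the union of the outgoing circles. The push across $D_0$ is an isotopy from $J$ to $fJ$ in $S\setminus X$. It sweeps over exactly one of the points $w_i$, namely $w_r$, and it does so once. So $J-f^{-q}J$ bounds a chain in $S\setminus X$ that covers $w_0$ once. Thus
$$\gamma_0\cdot J=A_0\cdot(J-f^{-q}J)=\pm1.$$

For $0<k<q-r$, no end of $\gamma_0$ lies between corresponding ends of $\gamma_k$ and $\gamma_{k+r}=F\gamma_k$. So \Cref{prop:annuli} gives
$$\gamma_{k+r}\cdot\gamma_0-\gamma_k\cdot\gamma_0=\pm\omega\sum_i(\gamma_k\cdot J^i)(\gamma_0\cdot J^i),$$
with a sign independent of $k$. Up to isotopy $f$ permutes the $J^i$ cyclically. So the sum of the right side over $r$ consecutive values of $k$ is $\pm\omega(r/h)(\gamma_0\cdot J)^2\ne0$.

If $k$ and $q-k$ both lie strictly between $0$ and $N$, then three of the four pairs of edges in $\gamma_k$ and $\gamma_0$ are disjoint, and $\gamma_k\cdot\gamma_0=-A_{k+q}\cdot A_0=-A_0\cdot A_{-k-q}$. Now (2) follows, since $N$ and $q$ are both $n+O(1/s)$.
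\end{proof}

\begin{prop}\label{prop:balanced}
We have $a'/b'=1+O(s)$ and $a/b=1+O(s)$.
\end{prop}
\begin{proof}
The second statement is the first one for $f^{-1}$. Let $c$ be a multiple of $r$ within $r$ of $\log_\lambda(b'/a')$. We must show that $c=O(1)$. Let $K$ be an interval of $\lfloor1/s\rfloor$ integers, all of the form $n+O(1/s)$.

For $k\in K$, the edges in the sums $\phi_A(k)$ and $\phi_B(k-c)$ have heights $a'\lambda^{k+O(1)}$. Each sum has one edge next to each vertical prong of $X$. By \Cref{lemma:cross}, each crossing of $A_0$ with one of these edges comes with a crossing of the adjacent prong, of the same sign and below the height of the edge. Conversely, suppose $A_0$ crosses the prong below the height of the edge. It cannot end inside the rectangle of the edge, so it crosses the edge unless it meets the top of the rectangle. The height of $A_0$ is $a'=O(s)\,a'\lambda^k$.

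It follows that $|\phi_A(k)-\phi_B(k-c)|$ is at most the number of crossings of $A_0$ with the vertical prongs at heights between $a'\lambda^{k-C}$ and $a'\lambda^{k+C}$, for some $C=O(1)$. Each crossing is counted for $O(1)$ values of $k$. It also gives a crossing of $A_0$ with one of $r$ fixed edges $A_{-i}$, where $i=\max K+O(1)$. Comparing widths and using \Cref{lemma:edges}(2), $A_0$ crosses $A_{-i}$ at most $\lambda^i=O(1/s)$ times. By \eqref{eq:rough} and \Cref{lemma:phi}(1), we conclude that
\begin{equation}\label{eq:average}
\sum_{k\in K}|\phi_A(k)-\phi_A(k-c)|=O(1/s).
\end{equation}

Suppose $c>k_0+1/s+r-N$, and let $K$ start at $k_0$. Then $\phi_A(k-c)=0$ on $K$. By \Cref{lemma:phi}(2), the sum in \eqref{eq:average} has order at least $1/s^2$, a contradiction. So $c\le O(1/s)$, and we can let $K$ start at $k_0+\max(c,0)$. Now $k$ and $k-c$ both lie in the range of \Cref{lemma:phi}(2). Every term in \eqref{eq:average} is therefore at least $|c|/r$, and $c=O(1)$.
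\end{proof}

\section{The lower bound}\label{sec:lower}

Let $E$ be the cross with the parameters $r,\mu,\nu,\lambda,a,a',b,b'$ found above. By \Cref{prop:two,prop:annuli,prop:balanced}, it is defined, and together with $q$ it is balanced.

\begin{lemma}\label{lemma:immersion}
There is an $f$-equivariant local isometry $\pi:E\to S$ that sends the centers to $X$ and $w_i$ to $w_i$. Its image is the union of the discs $D_k$ and the prongs of $X$.
\end{lemma}
\begin{proof}
For this proof, rescale the coordinates so that $a=a'=1$. The rectangles of $A_0$ and $B_0$ are then unit squares up to $o(1)$. They occupy quadrants of opposite signs at $w_0$. If these quadrants were adjacent, a prong of $X$ along one rectangle would either run into a point of $X$, or cross the other rectangle and give a point of bounded action. Both are impossible. So they are opposite among the six quadrants. Hence the angles of $D_0$ are $3\pi/2+o(1)$ at $w_0$ and $w_r$, and $o(1)$ at $X$. By Gauss--Bonnet, the interior of $D_0$ has total curvature $\pi$.

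By \eqref{eq:budget} and \eqref{eq:N}, there are only $o(n)$ points with three or more prongs besides the $w_i$. By \Cref{lemma:discs}, none of them is in the interior of $D_0$. So this interior contains exactly one cone point, which is 1-pronged.

The part of the sector between $A_0$ and $A_r$ maps into $D_0$. Otherwise a side of $D_0$ would enter and leave it through the hyperbola, whereas $\{uv\ge\epsilon\}$ is convex. The same holds for $B_0$ and $B_r$.

The double cover of $D_0$ branched at the cone point is a flat octagon with no interior cone points. Its four vertices over $w_0$ and $w_r$ develop to a parallelogram with sides $\sigma_0^A$ and $\sigma_0^B$. This is nearly a square of side $\sqrt2\rho$. Consecutive ones among these vertices are joined in the octagon by an arc of hyperbola of length $(1+o(1))\sqrt2\rho$. A shortest path between them therefore meets no other vertex, and so is straight. These four segments cut the octagon into four triangles and the parallelogram.

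Thus $D_0$ is the union of $P_0$ and the two triangles spanned by the origin and $\sigma^A_0,\sigma^B_0$. The iterates of these pieces, together with the prongs, define $\pi$.
\end{proof}

\begin{prop}\label{prop:closing}
The cross $E$ has a closing $\Psi$, and $\pi$ induces an isometry $E/\Psi\to S$.
\end{prop}
\begin{proof}
We return to the scaling of a balanced cross. Let $\zeta\in H$ be joined to some $w_{q+i}$, $i=O(1)$, by a path of bounded length. Project the path to $S$, and lift it to $V$ starting at $w_i$. The lift exists because it stays at bounded level. Let $\Psi(\zeta)$ be its endpoint.

Two choices of path combine to a path of bounded length from $w_{q+i}$ to some $w_{q+i'}$. Its lift ends at a point of bounded level over $\pi(w_{i'})$, and the only such point is $w_{i'}$. So $\Psi(\zeta)$ does not depend on the path. For the same reason $\Psi$ commutes with $f$ where defined, and it extends to an equivariant local isometry $H\to V$. Exchanging $H$ and $V$ gives its inverse. So $\Psi$ is a closing with $\pi\Psi=\pi$.

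The induced map $E/\Psi\to S$ is a local homeomorphism of closed surfaces, hence a covering. It is a bijection over the $q$ points $w_i$, so it has degree one.
\end{proof}

\begin{proof}[Proof of \Cref{thm:main}]
By \Cref{prop:upper}, it remains to show that $\lambda=\lambda_0$ and to identify the singularities.

By \Cref{prop:closing}, $S$ has $m=q-r\le n$ points with one prong, and $\gcd(m,h)=1$ since $S$ is connected. The other $n-m=o(n)$ marked points have period $o(n)$. Since $\pi$ is onto, \Cref{lemma:discs} shows that they lie in $X$. So $n-m$ is $0$ or $j$, a multiple of $h$ in either case. Hence $h$ is coprime to $n$. It divides $g-1$ by \Cref{prop:annuli}, so $h\le\ell$.

Now apply \Cref{prop:equation}. From \eqref{eq:closing} and \eqref{eq:size},
$$\frac2\ell\le\frac2h\le\frac{2\kappa}r=s\lambda^m+o(1)\le s_0\lambda_0^n+o(1)=\frac2\ell+o(1).$$
The integers involved are bounded, so $h=\ell$ and $\kappa=r/\ell$ for large $n$. By \Cref{prop:equation}(2), $j=\ell$, and then $r=2g-2+j=R$.

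Modulo $R$, the numbers $e_i-R$ run once through the nonzero multiples of $\ell$. The representatives of least absolute value are $\pm\ell,\pm2\ell,\dots,\pm(g-1)$. So \eqref{eq:closing} gives
$$\cosh((m+R)s)-\cosh(ms)\ge\cosh(Rs)+2\sum_{i=1}^{(g-1)/\ell}\cosh(i\ell s).$$
By \eqref{eq:sinh}, the left side increases strictly with $m$. As $m\le n$, we get $s\ge s_0$, with strict inequality unless $m=n$. Therefore $\lambda=\lambda_0$ and $m=n$. The cone points of $E/\Psi$ are then as stated.
\end{proof}

\begin{proof}[Proof of \Cref{cor:asymp}]
By \eqref{eq:size}, $ns_0+\log(ns_0)=\log n+\log(2/\ell)+o(1)$. So $ns_0/\log n\to1$, and $\log(ns_0)=\log\log n+o(1)$.
\end{proof}

\section{Discussion and further questions}\label{sec:questions}

We have not estimated $n_0(g)$, and the use of Dirichlet's theorem in \Cref{lemma:lefschetz} would make any bound from our proof very large. Can $n_0(g)$ be taken to be polynomial in $g$? In genus two, a good explicit threshold might bring the remaining values of $\delta_{2,n}$ within reach of computation.

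Our argument says nothing about closed surfaces of large genus, which were the case considered in \cite{AT24}. There the Lefschetz formula does not provide an orbit whose period is small compared with the Euler characteristic. However, the count of disjoint edges in \Cref{prop:two} uses the genus of the filled surface, which bounds for fully punctured maps do not see. It would be interesting to know whether a count of this kind restricts the veering triangulations that can produce $\delta_{g,0}$.

\end{document}
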